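\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newenvironment{claimproof}[1]
{\noindent\textit{Proof of Claim \ref{#1}}.}
{\hfill$\diamondsuit$\par\vspace{2.5mm}}

\title{Spectral Tur\'an theorems for hypergraphs:\\ beyond the bound of de Caen}
\author{Claude}
\date{Autonomous unpublished manuscript}

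\begin{document}
\maketitle

\begin{abstract}
In 1983, de Caen proved that the Tur\'an density of the complete $r$-graph on $k+1$ vertices
satisfies $\pi(K_{k+1}^r)\leq 1-1/\binom{k}{r-1}$. This density is also the optimal constant in
the hypergraph form of Nikiforov's spectral Tur\'an inequality. To our knowledge, the leading
term of de Caen's estimate for large $k$ has not been improved since. We show that the
estimate is not asymptotically sharp for any $r\geq 3$: there is $c_r>0$ such that
$\pi(K_{k+1}^r)\leq 1-(1+c_r)/\binom{k}{r-1}$ for all large $k$. For triple systems we prove
\[
\pi(K_{k+1}^3)\leq 1-\frac{20}{9k^2}
\]
for every $k\geq 3$. Asymptotically, de Caen's bound has $2$ in place of $20/9$, while Tur\'an's
conjecture predicts $4$. It follows that a $K_{k+1}^3$-free $3$-graph $H$ with $m$ edges has
spectral radius $\lambda(H)$ satisfying $\lambda^3(H)\leq 36\big(1-\frac{20}{9k^2}\big)m^2$. The main tool is a
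Motzkin--Straus inequality for systems of forbidden pairs and triples, in which the penalty
for a pair depends on local degrees.
\end{abstract}

\section{Notation}

An \emph{$r$-graph} $H$ consists of a finite vertex set $V(H)$ and a family $E(H)$ of $r$-subsets
of $V(H)$, called edges. We write $K_s^r$ for the complete $r$-graph on $s$ vertices. A set of
vertices is \emph{independent} if it contains no edge, and $\alpha(H)$ is the largest size of
such a set. Thus $H$ is $K_{k+1}^r$-free exactly when its complement has independence number
at most $k$. An $r$-graph is \emph{linear} if any two edges share at most one vertex. The
\emph{Tur\'an density} $\pi(K_{k+1}^r)$ is the limit, as $n\to\infty$, of the largest value of
$|E(H)|/\binom{n}{r}$ over $K_{k+1}^r$-free $r$-graphs of order $n$.

For a vector $\bm{x}$ indexed by vertices and a set $U$, put $x(U)=\sum_{v\in U}x_v$ and
$x^U=\prod_{v\in U}x_v$. Let $P_H(\bm{x})=r!\sum_{e\in E(H)}x^e$. The \emph{spectral radius} of $H$ is
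\[
\lambda(H)=\max\Big\{P_H(\bm{x}):\ \bm{x}\geq 0,\ \sum_v x_v^r=1\Big\},
\]
as in \cite{KLM2014,Nikiforov2014}. For $r=2$ this is the largest adjacency eigenvalue. Sums
written over $x,y$ or $a,b$ run over ordered pairs.

\section{A brief introduction to spectral Tur\'an inequalities}

Let $G$ be a $K_{k+1}$-free graph with $n$ vertices and $m$ edges. Motzkin and Straus
\cite{MS1965} proved that $P_G(\bm{x})\leq 1-1/k$ on the standard simplex. From this Wilf
\cite{Wilf1986} derived $\lambda(G)\leq(1-1/k)n$, and Nikiforov \cite{Nikiforov2002} derived
$\lambda^2(G)\leq 2(1-1/k)m$. Liu and Ning \cite{LN2023} used a Motzkin--Straus inequality with
local coefficients (see also \cite{Bradac2022,MT2023}) to obtain
\begin{equation}\label{eq:LN}
\lambda^2(G)\leq 2\sum_{e\in E(G)}\Big(1-\frac{1}{c(e)}\Big),
\end{equation}
where $c(e)$ is the largest order of a clique through $e$.

Several of the main conjectures on this subject for graphs have since been settled. Coutinho,
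Liu, Spier, Tang and Zhang proved the Bollob\'as--Nikiforov conjecture, and Shaik proved its local
form; see \cite{ZY2026} for these results and their equality cases. Liu, Tang and Zhang
\cite{LTZ2026} proved the Elphick--Wocjan strengthening of Wilf's bound.

For hypergraphs, even the analogue of Nikiforov's original inequality is not known with its
sharp constant. The following known fact (see \cite{Nikiforov2014}) explains why. We include the
short proof.

\begin{proposition}\label{prop:transfer}
Let $k\geq r\geq 2$ and $\pi=\pi(K_{k+1}^r)$. If $H$ is a $K_{k+1}^r$-free $r$-graph with $n$
vertices and $m$ edges, then
\begin{equation}\label{eq:transfer}
\lambda^r(H)\leq \pi\,(r!\,m)^{r-1}\qquad\text{and}\qquad \lambda(H)\leq \pi\, n^{r-1}.
\end{equation}
In neither inequality can $\pi$ be replaced by a smaller constant.
\end{proposition}

\begin{proof}
Let $\bm{y}$ lie in the standard simplex, and replace each vertex $v$ of $H$ by
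$\lfloor y_vN\rfloor$ copies. No edge contains two copies of one vertex, so this blow-up is
$K_{k+1}^r$-free. Its edge density tends to $P_H(\bm{y})$ as $N\to\infty$, whence
$P_H(\bm{y})\leq\pi$. If $\bm{x}$ attains $\lambda(H)$ and $y_v=x_v^r$, then H\"older's inequality
gives $\lambda^r(H)\leq (r!\,m)^{r-1}P_H(\bm{y})$. This proves the first inequality. A constant
vector $\bm{y}$ gives $r!\,m\leq\pi n^r$, and the second follows. Finally,
$\lambda(H)\geq r!\,m/n$, so Tur\'an-extremal $r$-graphs attain both bounds asymptotically.
\end{proof}

The spectral problem therefore coincides with Tur\'an's problem for complete hypergraphs, in
which de Caen proved the following general bound.

\begin{theorem}[de Caen \cite{deCaen1983}]\label{thm:deCaen}
For $k\geq r\geq 2$, we have $\pi(K_{k+1}^r)\leq 1-1/\binom{k}{r-1}$.
\end{theorem}

This is sharp for $r=2$. For $r=3$, Tur\'an \cite{Turan1961} conjectured that
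$\pi(K_{k+1}^3)=1-4/k^2$, whereas Theorem \ref{thm:deCaen} gives $1-(2+o(1))/k^2$.
Improvements of Theorem \ref{thm:deCaen} are known for $k=r$, by Giraud, Chung and Lu
\cite{CL1999}, and Lu and Zhao \cite{LZ2009}. Flag algebras give further improvements in individual small
cases, starting with Razborov \cite{Razborov2010}. See the surveys \cite{Keevash2011,Sidorenko1995}.
We know of no result that improves the leading term for fixed $r\geq3$ and $k\to\infty$.

We obtain such an improvement for every $r\geq 3$. Section \ref{sec:three} treats triple systems
with an explicit constant, and Section \ref{sec:general} treats all $r$ by a different argument.
Tur\'an's conjecture itself remains open.

\section{A Motzkin--Straus inequality for triple systems}\label{sec:three}

The main result of this section is stronger than Theorem \ref{thm:deCaen} for $r=3$ and all $k\geq 11$.

\begin{theorem}\label{thm:three}
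For every $k\geq 3$,
\[
\pi(K_{k+1}^3)\leq 1-\frac{20}{9k^2}.
\]
Consequently, every $K_{k+1}^3$-free $3$-graph $H$ with $n$ vertices and $m$ edges satisfies
\[
\lambda^3(H)\leq 36\Big(1-\frac{20}{9k^2}\Big)m^2
\qquad\text{and}\qquad
\lambda(H)\leq\Big(1-\frac{20}{9k^2}\Big)n^2.
\]
\end{theorem}

We work in the complement and look for independent sets. Once a vertex has been chosen, the
triples through it become forbidden pairs, so pairs and triples must be handled together.

A \emph{system} is a triple $\cS=(V,L,T)$, where $L$ is a graph and $T$ is a $3$-graph on $V$, and
no edge of $T$ contains an edge of $L$. Let $\alpha(\cS)$ be the largest size of a set that is
independent in both $L$ and $T$. Write $S_v$ for the closed neighborhood of $v$ in $L$, so that
$v\in S_v$. Write $N(x,y)$ for the set of $z$ with $\{x,y,z\}\in E(T)$. This set is empty when
$y\in S_x$. Given weights $\bm{w}\in\mathbb{R}_{\geq0}^V$, put
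\[
\beta_v=w(S_v),\qquad \delta_{xy}=w(N(x,y)),\qquad \tau_v=\sum_{u\in V}w_u\delta_{uv}.
\]
Finally, set $q=2/15$ and $\psi(b)=5-b-qb^2$, and define
\[
F(\cS,\bm{w})=\sum_{v\in V}w_v\,\psi(\beta_v)-2\sum_{e\in E(T)}w^e.
\]

\begin{theorem}\label{thm:MS}
For every system $\cS$ and all nonnegative weights $\bm{w}$, we have
$F(\cS,\bm{w})\leq 5\,\alpha(\cS)$.
\end{theorem}

The proof averages an induction hypothesis over the choice of a vertex, using a function of the
degrees. This is the method of Shearer \cite{Shearer1991}. Passing from triples to pairs is the
usual bookkeeping for greedy independent sets in hypergraphs; see \cite{BB2016}. Two further
points make the argument work. We maximize over the system as well as over the weights, which
bounds the codegrees $\delta_{xy}$. We also take $\psi$ strictly concave, and pay for this with
the triples that become redundant at each step.

\begin{proof}
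We show by induction on $k$ that $\alpha(\cS)\leq k$ implies $F(\cS,\bm{w})\leq 5k$. If $k=0$,
then $V$ is empty and $F=0$.

Let $k\geq1$ and fix a finite set $V_0$. Consider all weighted systems with $V\subseteq V_0$ and
$\alpha(\cS)\leq k$. There are finitely many such systems, and
$F(\cS,\bm{w})\leq\sum_v w_v\psi(w_v)$ tends to $-\infty$ as $\|\bm{w}\|\to\infty$. Hence some pair
$(\cS,\bm{w})$ maximizes $F$, and it suffices to bound $F$ for this pair. After deleting vertices
of weight zero, we may assume that all weights are positive and that $V\neq\emptyset$.

Call $(x,y)$ a \emph{free pair} if $y\notin S_x$, and let $\sum^*$ denote summation over ordered
free pairs. Put
\[
\mu_v=-\psi'(\beta_v)=1+2q\beta_v,\qquad
\mu_{xy}=\frac{\mu_x+\mu_y}{2},\qquad
M_v=\sum_{u\in S_v}w_u\mu_u,\qquad
\gamma_{xy}=w(S_x\cap S_y).
\]
Since $\psi$ is quadratic,
\begin{equation}\label{eq:taylor}
\psi(\beta_v+h)=\psi(\beta_v)-\mu_vh-qh^2\qquad\text{for all real }h.
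\end{equation}

\begin{claim}\label{cl:stationary}
For every $v\in V$, we have $\tau_v=\psi(\beta_v)-M_v$ and $\beta_v\leq 5/2$.
\end{claim}

\begin{claimproof}{cl:stationary}
The identity says that $\partial F/\partial w_v=0$. As $M_v\geq\beta_v$, it gives
$0\leq\tau_v\leq5-2\beta_v$.
\end{claimproof}

\begin{claim}\label{cl:free}
Every free pair $(x,y)$ satisfies $\mu_{xy}-(1-2q)\delta_{xy}-q\gamma_{xy}\geq0$.
\end{claim}

\begin{claimproof}{cl:free}
Add $xy$ to $L$, and delete from $T$ all triples containing $x$ and $y$. The result is a system
whose independent sets are independent in $\cS$. By \eqref{eq:taylor}, the value of $F$ changes by
\[
w_xw_y\big(2\delta_{xy}-2\mu_{xy}-q(w_x+w_y)\big).
\]
By maximality this is not positive, so $\delta_{xy}\leq\mu_{xy}+q(w_x+w_y)/2$. Since
$x\in S_x\setminus S_y$, we have $w_x+\gamma_{xy}\leq\beta_x$, and likewise
$w_y+\gamma_{xy}\leq\beta_y$. Therefore
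\[
\mu_{xy}-(1-2q)\delta_{xy}-q\gamma_{xy}
\geq q\Big(2\mu_{xy}-\frac{w_x+w_y}{2}-\gamma_{xy}\Big)
\geq q\Big(2-\frac{\beta_x+\beta_y}{2}(1-4q)\Big).
\]
The last expression is positive, because $1-4q=7/15$ and $\beta_x,\beta_y\leq5/2$.
\end{claimproof}

For $v\in V$, define a system $\cS_v$ on $W=V\setminus S_v$ as follows. Its graph consists of
$L[W]$ and the \emph{new pairs} $ab$ with $\{v,a,b\}\in E(T)$. These pairs lie in $W$ and are not
edges of $L$. Its triples are the edges of $T[W]$ that contain no new pair. If $I$ is independent
in $\cS_v$, then $I\cup\{v\}$ is independent in $\cS$. Thus $\alpha(\cS_v)\leq k-1$. Let
\[
D_v=F(\cS,\bm{w})-F(\cS_v,\bm{w}|_W).
\]
By induction, it suffices to find a vertex with $D_v\leq5$. The triples made redundant by the new
pairs are measured by
\[
R_v=\sum_{a,b:\ v\in N(a,b)}w_aw_b\,w\big(N(a,b)\setminus S_v\big)\ \geq 0.
\]

\begin{claim}\label{cl:link}
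For every $v\in V$,
\[
D_v\leq\beta_vM_v+\sum_{u\in V}w_u\mu_u\delta_{uv}
-\sideset{}{^*}\sum_{x,y\in S_v}w_xw_y(\mu_{xy}-\delta_{xy})
+q\sum_{u\notin S_v}w_u(\gamma_{uv}-\delta_{uv})^2-\frac{R_v}{3}.
\]
\end{claim}

\begin{claimproof}{cl:link}
In $\cS_v$, the closed neighborhood of $u\in W$ has weight $\beta_u-\gamma_{uv}+\delta_{uv}$.
By \eqref{eq:taylor}, passing from $\cS$ to $\cS_v$ lowers the first sum in $F$ by
\begin{equation}\label{eq:first}
\sum_{x\in S_v}w_x\psi(\beta_x)
+\sum_{u\in W}w_u\big(\mu_u(\delta_{uv}-\gamma_{uv})+q(\gamma_{uv}-\delta_{uv})^2\big).
\end{equation}

Two disjoint families of triples disappear. The first consists of the triples meeting $S_v$.
Since $j-\binom{j}{2}\leq1$ for $j=1,2,3$, these satisfy
\begin{equation}\label{eq:second}
2\sum_{e\in E(T):\ e\cap S_v\neq\emptyset}w^e
\geq\sum_{x\in S_v}w_x\tau_x-\sum_{x,y\in S_v}w_xw_y\delta_{xy}.
\end{equation}
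The second consists of the triples inside $W$ that contain a new pair. Every term of $R_v$ comes
from such a triple $e$, and $e$ contributes at most $6w^e$ to $R_v$. So this family contributes at
least $R_v/3$ to $2\sum_e w^e$.

Thus $D_v$ is at most \eqref{eq:first}, minus the right-hand side of \eqref{eq:second}, minus
$R_v/3$. By Claim \ref{cl:stationary},
\[
\sum_{x\in S_v}w_x\big(\psi(\beta_x)-\tau_x\big)=\sum_{x\in S_v}w_xM_x
=\sum_{u\in V}w_u\mu_u\gamma_{uv}.
\]
The terms with $u\in W$ cancel the corresponding terms of \eqref{eq:first}. The others give
\[
\sum_{u\in S_v}w_u\mu_u\big(\beta_v-w(S_v\setminus S_u)\big)
=\beta_vM_v-\sideset{}{^*}\sum_{x,y\in S_v}w_xw_y\mu_{xy}.
\]
As $\delta$ vanishes on pairs that are not free, the claim follows.
\end{claimproof}

\begin{claim}\label{cl:average}
$\displaystyle\sum_vw_vD_v\leq\sum_vw_v\big(\beta_vM_v+(1+3q\beta_v)\tau_v\big)$.
\end{claim}

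\begin{claimproof}{cl:average}
Since $w(N(a,b)\setminus S_v)\geq\delta_{ab}-\beta_v$,
\[
\sum_vw_vR_v\geq\sum_{a,b}w_aw_b\sum_{v\in N(a,b)}w_v(\delta_{ab}-\beta_v)
=\sideset{}{^*}\sum_{a,b}w_aw_b\delta_{ab}^2-\sum_vw_v\beta_v\tau_v.
\]
Replace $R_v/3$ by the smaller quantity $qR_v$ in Claim \ref{cl:link}, multiply by $w_v$, and sum
over $v$. The vertices $v$ with $x,y\in S_v$ have total weight $\gamma_{xy}$. We obtain
\begin{align*}
\sum_vw_vD_v\leq{}&\sum_vw_v\big(\beta_vM_v+\mu_v\tau_v+q\beta_v\tau_v\big)\\
&-\sideset{}{^*}\sum_{x,y}w_xw_y\Big(\gamma_{xy}(\mu_{xy}-\delta_{xy})
-q(\gamma_{xy}-\delta_{xy})^2+q\delta_{xy}^2\Big).
\end{align*}
The last bracket equals $\gamma_{xy}\big(\mu_{xy}-(1-2q)\delta_{xy}-q\gamma_{xy}\big)$, which is
nonnegative by Claim \ref{cl:free}.
\end{claimproof}

Now let
\[
h(b)=1+\frac{2b}{5}+\frac{b^2}{30},\qquad g(b)=b-h(b).
\]
We have $1+3q\beta_v\leq h(\beta_v)$ and $\tau_v\geq0$. So Claims \ref{cl:average} and
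\ref{cl:stationary} give
\[
\sum_vw_vD_v\leq\sum_vw_v\big(h(\beta_v)\psi(\beta_v)+g(\beta_v)M_v\big).
\]
The function $g$ is increasing on $[0,5/2]$, and $\mu_v$ increases with $\beta_v$. Hence
\[
\sum_vw_vg(\beta_v)(\beta_v\mu_v-M_v)
=\frac12\sum_v\sum_{u\in S_v}w_uw_v\big(g(\beta_v)-g(\beta_u)\big)(\mu_v-\mu_u)\geq0,
\]
and we may replace $M_v$ by $\beta_v\mu_v$ in the preceding bound. Expanding the polynomials,
\[
h(b)\psi(b)+g(b)\,b\,(1+2qb)=5-\frac{b^2}{150}\big(2b^2-6b+5\big)\leq5,
\]
since $2b^2-6b+5$ has negative discriminant. Therefore $\sum_vw_vD_v\leq5\sum_vw_v$, and some
vertex has $D_v\leq5$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $H$ be a $K_{k+1}^3$-free $3$-graph of order $n$ with $(1-t)\binom n3$ edges. Apply Theorem
\ref{thm:MS} with $L$ edgeless, $T$ the complement of $H$, and all weights equal to $3k/(2n)$. Then
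\[
5k\geq\frac{3k}{2}\,\psi\Big(\frac{3k}{2n}\Big)-\frac t3\Big(\frac{3k}{2}\Big)^3
=\frac{15k}{2}-\frac{9tk^3}{8}-o(1)
\]
as $n\to\infty$. Hence $t\geq20/(9k^2)-o(1)$. The spectral bounds follow from Proposition
\ref{prop:transfer}.
\end{proof}

Theorem \ref{thm:MS} applies equally to sparse $3$-graphs.

\begin{corollary}\label{cor:alpha}
Every $3$-graph $T$ with $n$ vertices and average degree $d\geq1$ satisfies
\[
\alpha(T)\geq\Big(\frac{\sqrt{10}}{3}-O(d^{-1/2})\Big)\frac{n}{\sqrt d}.
\]
\end{corollary}

\begin{proof}
Take $L$ edgeless and all weights equal to $w=\sqrt{5/(2d)}$. As $T$ has $dn/3$ edges,
\[
5\alpha(T)\geq n\Big(5w-w^2-qw^3-\frac{2d}{3}w^3\Big)=n\Big(\frac{10w}{3}-O(w^2)\Big).\qedhere
\]
\end{proof}

Here $\sqrt{10}/3>1.054$. The bound of Caro and Tuza \cite{CT1991} gives the constant $0.886\ldots$,
and de Caen's gives $1$. Disjoint unions of complete $3$-graphs show that the constant cannot
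exceed $\sqrt2$.

\begin{remark}
The concavity of $\psi$ is what takes us past Theorem \ref{thm:deCaen}. With the linear function
$4-b$ in place of $\psi$, the same argument gives $F\leq4\alpha$, which leads only to the
constant $16/9$. Also, a single vertex of weight $11/6$ has $F>4.98$, so the factor $5$ in
Theorem \ref{thm:MS} is nearly optimal for our choice of $F$.
\end{remark}

\section{Hypergraphs of arbitrary uniformity}\label{sec:general}

We now show that graphs are the only case in which Theorem \ref{thm:deCaen} is asymptotically
sharp for large cliques.

\begin{theorem}\label{thm:general}
For every $r\geq3$ there are $c_r>0$ and $k_r$ such that, for all $k\geq k_r$,
\[
\pi(K_{k+1}^r)\leq1-\frac{1+c_r}{\binom{k}{r-1}}.
\]
Consequently, both inequalities in \eqref{eq:transfer} hold with this number in place of $\pi$.
\end{theorem}

\begin{remark}
The constant $c_r$ given by the proof is very small, and we have not tried to optimize it.
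\end{remark}

The proof separates two cases. If few edges contain a set of large codegree, we find a linear
subhypergraph with a large independent set. Otherwise, a random set is independent more often
than de Caen's counting argument allows. We use two known results. The first extends a theorem of
Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi \cite{AKPSS1982}.

\begin{lemma}[Duke--Lefmann--R\"odl \cite{DLR1995}]\label{lem:DLR}
For every $r\geq3$ there are $b>0$ and $d_0$ with the following property. If $d\geq d_0$, then every
linear $r$-graph with $N$ vertices and maximum degree at most $d$ has an independent set of size
at least $bN(\log d/d)^{1/(r-1)}$.
\end{lemma}

\begin{lemma}[Harris \cite{Harris1960}]\label{lem:Harris}
Let $X$ be a random subset of a finite set, with elements chosen independently. If
$A_1,\ldots,A_s$ are decreasing events for $X$, then
$\PP(A_1\cap\cdots\cap A_s)\geq\prod_i\PP(A_i)$.
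\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $b$ and $d_0$ from Lemma \ref{lem:DLR}. Choose $D\geq2$ so that $d=4rD^{r-1}$ satisfies
$d\geq d_0$ and $b(\log d)^{1/(r-1)}\geq16r$. Set
\[
\eta=2^{-r-3}D^{-2r},\qquad \varepsilon=\frac{\eta^2}{12},\qquad c=c_r=\varepsilon^{r-1}.
\]
Define $\kappa>0$ by $\kappa^{r-1}=(r-1)!\binom{k}{r-1}$, so that $\kappa\geq k-r+2$. Let $k$ be so
large that $2\kappa>k$ and $\varepsilon^{2r-1}\kappa\geq r$. From now on $k$ is fixed, and $o(1)$
refers to $n\to\infty$.

Suppose that the asserted bound fails. Passing to complements, for every large $n$ we get an
$r$-graph $G$ of order $n$ with $\alpha(G)\leq k$ and $m\leq(1+c)\binom nr/\binom{k}{r-1}$ edges.
With $\rho=\kappa/n$, this gives
\begin{equation}\label{eq:m}
m\rho^r\leq\frac{(1+c)\kappa}{r}\leq\kappa.
\end{equation}

We remove edges from $G$ in groups. Suppose that some set $\sigma$ with $2\leq|\sigma|\leq r-1$ lies
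in at least $\eta\rho^{|\sigma|-r}$ remaining edges. Then remove all these edges, and call them a
\emph{bundle} with \emph{core} $\sigma$. Repeat until no such set is left. Let $G_0$ consist of the
remaining edges, and let $m_1$ be the total number of edges in bundles.

\begin{claim}\label{cl:bundles}
$m_1\rho^r\geq\eta\kappa$.
\end{claim}

\begin{claimproof}{cl:bundles}
Assume not. Let $Y$ contain each vertex independently with probability $D\rho$, so that
$\E|Y|=D\kappa$. The expected number of bundled edges in $Y$ is at most
$\eta D^r\kappa\leq\kappa/8$. By \eqref{eq:m}, the expected number of pairs of edges of $G_0[Y]$
sharing at least two vertices is at most
\[
\sum_{j=2}^{r-1}m\binom rj\eta\rho^{j-r}(D\rho)^{2r-j}\leq2^r\eta D^{2r}\kappa=\frac\kappa8.
\]
The expected number of vertices of degree greater than $d$ in $G[Y]$ is at most
$rm(D\rho)^r/d\leq D\kappa/4$.

Delete the vertices of large degree, one vertex from each bundled edge, and one vertex from each
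of the above pairs of edges. For some outcome at least $D\kappa/2$ vertices remain. They induce in
$G$ a linear $r$-graph of maximum degree at most $d$. Lemma \ref{lem:DLR} now yields
\[
\alpha(G)\geq\frac{b\kappa(\log d)^{1/(r-1)}}{2(4r)^{1/(r-1)}}\geq2\kappa>k,
\]
a contradiction.
\end{claimproof}

Let $v_1,v_2,\ldots$ be independent uniformly random vertices. Call a finite sequence of vertices
\emph{good} if any $r$ of its terms are distinct and do not form an edge of $G$. Let $z_s$ be the
probability that $(v_1,\ldots,v_s)$ is good. Then $z_s=1$ for $s<r$, and $z_{k+1}=0$. The next claim
comes from de Caen's extension \cite{deCaen1983} of the Moon--Moser inequality. We reproduce
the argument in the form that we need.

\begin{claim}\label{cl:MM}
For all $s\geq0$, we have $z_s\leq\exp\big(-\binom sr/\binom{k}{r-1}\big)$.
\end{claim}

\begin{claimproof}{cl:MM}
Let $\ell$ be the largest integer with $z_\ell>0$, so $r-1\leq\ell\leq k$. Fix $s$ with $r\leq s\leq\ell$.
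Let $Z$ count the positions of $(v_1,\ldots,v_{s+1})$ whose deletion leaves a good sequence. If the
whole sequence is good, then $Z=s+1$. Otherwise some $r$ positions witness the failure, and
$Z\leq r$. Hence
\[
\E\,Z(Z-1)\leq(r-1)\E Z+(s+1)(s-r+1)z_{s+1}.
\]
We have $\E Z=(s+1)z_s$. Conditioning on the $s-1$ terms common to two deletions and using the
Cauchy--Schwarz inequality gives $\E\,Z(Z-1)\geq s(s+1)z_s^2/z_{s-1}$. In terms of
$g_s=1-z_{s+1}/z_s$, these relations read
\[
(s-r+1)g_s\leq s\,g_{s-1}.
\]
So $g_s/\binom{s}{r-1}$ is nonincreasing for $r-1\leq s\leq\ell$. As $g_\ell=1$, it follows that
$g_s\geq\binom{s}{r-1}/\binom{k}{r-1}$ in this range. For $s\leq\ell$, the claim now follows from
$z_s=\prod_{i=r-1}^{s-1}(1-g_i)$ and $\sum_{i<s}\binom{i}{r-1}=\binom sr$. For $s>\ell$ it is trivial.
\end{claimproof}

Let $N$ be a Poisson variable with mean $\nu=\varepsilon\kappa$, independent of the $v_i$, and let
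$X=\{v_1,\ldots,v_N\}$. Then $X$ contains each vertex independently with probability
\[
p=1-e^{-\varepsilon\rho}=(1+o(1))\varepsilon\rho.
\]
Write $\Pi$ for the probability that $X$ is independent in $G$, and put
$\Lambda=\varepsilon^r\kappa/r$. The next two claims bound $\Pi$ from both sides.

\begin{claim}\label{cl:upper}
$\Pi\leq\exp\big(-\Lambda+\frac32\varepsilon^{2r-1}\kappa\big)+o(1)$.
\end{claim}

\begin{claimproof}{cl:upper}
The sequence $(v_1,\ldots,v_N)$ has a repeated term with probability at most $\nu^2/(2n)$. If it has
none and $X$ is independent, then the sequence is good. So $\Pi\leq\E z_N+o(1)$.

Put $a=\varepsilon^{r-1}$. We have $\binom Nr\geq\max\{N-r,0\}^r/r!$. Bounding the convex function
$\max\{x,0\}^r$ below by its tangent at $x=\nu$ gives
\[
\binom Nr\Big/\binom{k}{r-1}\geq\Lambda+a(N-r-\nu).
\]
Moreover, $\E e^{-a(N-\nu)}=\exp\big(\nu(e^{-a}-1+a)\big)\leq\exp(\nu a^2/2)$. By Claim \ref{cl:MM},
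\[
\E z_N\leq\exp\Big(-\Lambda+ar+\frac12\varepsilon^{2r-1}\kappa\Big).
\]
Finally, $ar\leq r\leq\varepsilon^{2r-1}\kappa$.
\end{claimproof}

\begin{claim}\label{cl:lower}
$\Pi\geq\exp\big(-\Lambda+\frac53\varepsilon^{2r-1}\kappa\big)-o(1)$.
\end{claim}

\begin{claimproof}{cl:lower}
Let $\cB$ be a bundle whose core $\sigma$ has size $j$. Let $p_{\cB}$ be the probability that $X$
contains an edge of $\cB$, and set $y=|\cB|p^{r-j}/(1-p)$. Apply Lemma \ref{lem:Harris} to the events
$e\setminus\sigma\not\subseteq X$ with $e\in\cB$. This gives
\[
p_{\cB}\leq p^j\big(1-(1-p^{r-j})^{|\cB|}\big)\leq p^j(1-e^{-y}).
\]
Here we used that $1-x\geq e^{-x/(1-p)}$ for $0\leq x\leq p$.

Since $|\cB|\geq\eta\rho^{j-r}$ and $j\geq2$, for large $n$ we have
$y\geq y_0:=\eta\varepsilon^{r-2}/2$. The function $(1-e^{-y})/y$ is decreasing, and its value at
$y_0\leq1$ is at most $1-y_0/3$. Hence
\[
p_{\cB}\leq\Big(1-\frac{y_0}{3}\Big)\frac{|\cB|p^r}{1-p}.
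\]
Clearly also $p_{\cB}\leq p$. Apply Lemma \ref{lem:Harris} again, with one event for each bundle and
one for each edge of $G_0$. Together with \eqref{eq:m} and Claim \ref{cl:bundles}, this gives
\[
\log\Pi\geq-\frac{p^r}{(1-p)^2}\Big(m-\frac{y_0}{3}m_1\Big)
\geq-(1+c)\Lambda+\frac{\eta^2}{6}\varepsilon^{2r-2}\kappa-o(1).
\]
By our choice of constants, $c\Lambda\leq\frac13\varepsilon^{2r-1}\kappa$ and $\eta^2/6=2\varepsilon$.
The claim follows.
\end{claimproof}

Since $5/3>3/2$, Claims \ref{cl:upper} and \ref{cl:lower} contradict each other for large $n$.
This proves the bound on the Tur\'an density, and Proposition \ref{prop:transfer} gives the
spectral statement.
\end{proof}

\section{Concluding remarks}

We have improved the leading term of de Caen's bound for large cliques in every uniformity
$r\geq3$, and with it the hypergraph forms of the inequalities of Wilf and Nikiforov. For triple
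systems, Theorem \ref{thm:three} and Tur\'an's constructions give
\[
\frac{20}{9}\leq k^2\big(1-\pi(K_{k+1}^3)\big)\leq4\qquad(k\geq3).
\]
The gap remains wide. Our function $F$ sees only the degrees in the graph $L$. A function that also
counts triangles of $L$, or records the codegrees of $T$, may give a larger constant.

For general $r$, the constant obtained in Section \ref{sec:general} decreases rapidly with $r$.

\begin{problem}
Does Theorem \ref{thm:general} hold with a constant $c_r$ independent of $r$? Can one take
$c_r\to\infty$ as $r\to\infty$?
\end{problem}

We close by asking for a local version of \eqref{eq:transfer}. For $r=2$ it is exactly \eqref{eq:LN}.

\begin{problem}
Let $H$ be an $r$-graph, and let $c(e)$ be the largest order of a complete subhypergraph containing
the edge $e$. Is it true that
\[
\lambda^r(H)\leq\Big(r!\sum_{e\in E(H)}\pi\big(K_{c(e)+1}^r\big)^{1/(r-1)}\Big)^{r-1}\,?
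\]
\end{problem}

\end{document}
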